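\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand\phi\varphi
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\VV{\mathbb V}
\newcommand\EE{\mathbb E}
\newcommand\Prob{\mathbf P}
\newcommand\Ex{\mathbf E}
\DeclareMathOperator\Var{Var}

\title[Delocalisation for arbitrary convex potentials]{Logarithmic delocalisation of height functions\\with an arbitrary convex potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lammers and Ott proved that integer-valued height functions on planar graphs delocalise at high temperature if the potential is convex and Lipschitz. We remove the planarity and Lipschitz assumptions, and make the result quantitative. Our main theorem applies to any convex potential, on any graph of at most quadratic volume growth, with any boundary condition: if the height difference across each edge has variance at least $\sigma^2$, and $\sigma$ exceeds a constant, then the covariance of the heights dominates a constant times $\sigma^2$ times the Green function. Logarithmic delocalisation follows at high temperature at any given slope. The examples include the potential $|k|^p$ for $p>2$, uniformly random $M$-Lipschitz functions for large $M$, and the solid-on-solid model at every temperature when both coordinates of the slope are large. The proof uses a multiscale coupling with a real-valued model, and a discrete Pr\'ekopa--Leindler inequality.
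\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background on the roughening transition}

An interface in three-dimensional space can be modelled by a random function $\phi:\Z^2\to\Z$ with weight $\exp(-\beta\sum_{xy}V(\phi_y-\phi_x))$. The choices $V(k)=|k|$ and $V(k)=k^2$ give the solid-on-solid model and the discrete Gaussian model. At low temperature and with flat boundary conditions, a contour argument shows that the heights have bounded variance~\cite{BW}: the interface is \emph{localised}. At high temperature the variance is expected to grow like the logarithm of the distance to the boundary, regardless of the details of the potential and the lattice. For real-valued heights the corresponding lower bound is known in great generality~\cite{ISV,MP}. For integer-valued heights, each existing proof needs some special feature of the potential or the graph.

\subsection{Delocalisation of integer-valued height functions}

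The results closest to ours are the following.
\begin{enumerate}
\item Fr\"ohlich and Spencer~\cite{FS} treated the discrete Gaussian and solid-on-solid models by a multiscale expansion; see~\cite{GS} for tilted Gaussian models. Ott and Schweiger~\cite{OS} proved that on $\Z^2$, for $V(k)=|k|^p$ with $0<p\leq2$ and small $\beta$, the covariance dominates $\beta^{-c}$ times the Green function for some universal $c>0$, uniformly in the boundary condition. The method needs an analytic extension of $e^{-\beta V}$ whose logarithm has a small second derivative on the whole real line.
\item Percolation arguments give qualitative delocalisation on shift-invariant planar graphs. Sheffield~\cite{Sheffield} covers slopes outside the dual lattice. Lammers and Ott~\cite{LO} cover all slopes for convex Lipschitz potentials when $\beta\leq(\log2)/2m$, where $m$ is the maximum degree. Lammers~\cite{Cubic} allows general symmetric convex potentials, but needs $m\leq3$. Logarithmic bounds at zero slope were obtained for super-Gaussian potentials in~\cite{Dichotomy}, for Lipschitz functions on cubic lattices in~\cite{Karrila}, and for $1$-Lipschitz functions on the triangular lattice in~\cite{GM}.
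\item Correlation inequalities extend the scope of the percolation arguments~\cite{AHPS,EL}. In this way Dario, van Engelenburg, and Garban~\cite{DEG} proved delocalisation with zero boundary conditions on non-planar shift-invariant graphs, when $e^{-V}$ is a mixture of Gaussians.
\item Scaling limits are available for particular models. We refer to~\cite{BPR,OpenAI} for the discrete Gaussian model, and to~\cite{LL1,LL2} for tilted interfaces at low temperature.
\end{enumerate}
To our knowledge, delocalisation on the square lattice was not known for $|k|^p$ with $p>2$, or for uniformly random $M$-Lipschitz functions with $M$ large.

\subsection{An informal description of the main results}

Our first result says that a height function with a convex potential which fluctuates enough across every single edge fluctuates at least like a Gaussian free field on all scales (Theorem~\ref{thm:main}). It assumes no planarity, shift-invariance, symmetry, or smoothness. We deduce that on any shift-invariant graph, every finite convex potential delocalises logarithmically at any given slope when $\beta$ is small (Theorem~\ref{thm:slope}). For Lipschitz potentials, convex or not, and for convex potentials with bounded second differences, the bounds are uniform in the boundary condition and no Gibbs measure exists at all (Theorem~\ref{thm:uniform}). Among finite convex potentials on $\Z^2$, bounded second differences are also necessary for this last conclusion. For $|k|^p$ we obtain the factor $\beta^{-2/p}$ in place of the factor $\beta^{-c}$ of~\cite{OS}.

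These results rest on a criterion which does not involve convexity (Theorem~\ref{thm:flat}). To prove it, we add noise to the heights. This produces a real-valued model in which the integer constraint survives only on a sparse set of defects. We then add noise around each defect on larger and larger scales, and each addition erases the constraint there with high probability. A Mermin--Wagner argument applies to what remains.

Splitting an interaction into a smooth part and sparse defects is an idea of Ioffe, Shlosman, and Velenik~\cite{ISV}. The distinction between charged and neutral objects and the choice of scales are modelled on~\cite{FS}, although we use neither a Fourier expansion nor complex translations. For convex potentials we also show that edges on which the potential is steep are exponentially rare. This is a relative of the controlled gradients property of real-valued surfaces~\cite{MP,CP}. Our tool here is the inequality of~\cite{KL,HKS}, whose continuous counterpart was applied to random surfaces in~\cite{MagPeled}.

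Three limitations should be stated. Our temperature thresholds are not explicit, and are far worse than the one in~\cite{LO}. We prove no upper bounds on the variance. Finally, the prediction recalled in~\cite{LO}, that the solid-on-solid model delocalises at every temperature and every nonzero slope, is proved here only for slopes with two large coordinates.

\subsection{Organisation of the article}

Section~\ref{sec:main} gives the definitions and statements, and Section~\ref{sec:background} collects facts about log-concavity. Section~\ref{sec:flat} proves Theorem~\ref{thm:flat}, and Section~\ref{sec:convex} derives Theorem~\ref{thm:main} from it. The remaining results are proved in Section~\ref{sec:slope}.

\section{Main results}\label{sec:main}

\subsection{Height function models}

\begin{definition}[graphs]
Throughout, $\mathbb G=(\VV,\EE)$ is a connected simple graph with distance $d$, whose closed balls satisfy
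\[
|B(x,r)|\leq Dr^2\qquad\text{for all $x\in\VV$ and $r\geq1$.}
\]
In particular, all degrees are less than $D$. We call $\mathbb G$ \emph{shift-invariant} if $\VV$ is a locally finite subset of $\R^2$ and $\mathbb G$ is invariant under a lattice $\mathcal L\subset\R^2$ of rank two. Edges are allowed to cross. The growth condition holds for some $D$ on any such graph of finite degree.
\end{definition}

The letters $c$ and $C$ denote positive constants which depend only on $D$ and may change from line to line. The letters $U$ and $\Lambda$ denote finite proper subsets of $\VV$, and $\EE(U)$ is the set of edges with an endpoint in $U$. Each edge $e=xy$ has a reference orientation, and $\nabla\phi_e:=\phi_y-\phi_x$.

\begin{definition}[potentials]
A \emph{potential} is a family of functions $V_{xy}:\Z\to\R\cup\{\infty\}$ indexed by the directed edges, with $V_{yx}(k)=V_{xy}(-k)$. The temperature is included in $V$ unless $\beta$ is displayed. The potential is \emph{convex} if each $V_e$ is finite precisely on an interval and is convex there. In that case we extend $V_e$ to $\R$ by linear interpolation.
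\end{definition}

\begin{definition}[Gibbs measures, pure measures]
The \emph{local measure} $\gamma_\Lambda(\cdot,\xi)$ is the probability measure on the functions $\phi:\VV\to\Z$ that equal $\xi$ off $\Lambda$, with weights proportional to $\exp(-\sum_{e\in\EE(\Lambda)}V_e(\nabla\phi_e))$. We only consider it when the total weight is positive and finite. A probability measure $\mu$ is \emph{Gibbs in $U$} if $\mu=\mu\gamma_U$. It is a \emph{Gibbs measure} if $\mathbb G$ is infinite and this holds for all $U$. We say that $\mu$ is \emph{pure in $U$} if it is a local measure in some $\Lambda\supset U$, or an extremal Gibbs measure.
\end{definition}

\begin{definition}[roughness]
Let $\Delta_U$ be the graph Laplacian on $U$ with Dirichlet boundary conditions, and put $\|f\|_U^2:=\langle f,\Delta_U^{-1}f\rangle$ for $f:U\to\R$. A measure $\mu$ is \emph{$s$-rough in $U$} if
\[
\mu\big(|\langle f,\phi\rangle-m|\geq s\|f\|_U\big)\geq1/2\qquad\text{for all $f:U\to\R$ and $m\in\R$.}
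\]
\end{definition}

If $n=d(x,\VV\smallsetminus U)\geq2$, then the function $\log^+(n/(1\vee d(x,\cdot)))$ vanishes off $U$ and has Dirichlet energy at most $C\log n$. Hence $\|\delta_x\|_U^2\geq c\log n$. An $s$-rough measure therefore satisfies
\[
\Var\langle f,\phi\rangle\geq\tfrac12s^2\langle f,\Delta_U^{-1}f\rangle
\qquad\text{and}\qquad
\Var(\phi_x)\geq cs^2\log d(x,\VV\smallsetminus U).
\]
It also follows that no probability measure on an infinite graph is $s$-rough in every $U$ for a fixed $s>0$.

\begin{definition}[slopes, periodic measures]
Let $\mathbb G$ and $V$ be invariant under $\mathcal L$. A measure with an $\mathcal L$-invariant gradient has \emph{slope} $u\in(\R^2)^*$ if $\mu(\phi_{x+\theta}-\phi_x)=u(\theta)$ for all $\theta\in\mathcal L$. Fix a root $o\in\VV$, let $n\geq2$ be such that the torus $\mathbb G/n\mathcal L$ is a simple graph, and suppose that $u(n\mathcal L)\subset\Z$. The \emph{periodic measure} of slope $u$ is supported on the functions with $\phi_o=0$ and $\phi_{x+\theta}=\phi_x+u(\theta)$ for $\theta\in n\mathcal L$, and has weights proportional to $\exp(-\sum_{e\in\EE/n\mathcal L}V_e(\nabla\phi_e))$.
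\end{definition}

The gradient of a periodic measure is $\mathcal L$-invariant. After subtracting a fixed function in its support, the measure becomes a local measure on the torus, for a translated potential and with $U$ the complement of $o$. Roughness of a periodic measure refers to this set $U$. The torus satisfies the growth condition with the same $D$.

\subsection{Statement of the main results}

The constants $\sigma_0$, $\ell_0$, and $\varepsilon_0$ below are positive and depend only on $D$.

\begin{theorem}[local fluctuations imply global fluctuations]\label{thm:main}
Let $V$ be a convex potential, let $\mu$ be pure in $U$, and let $\sigma\geq\sigma_0$. Suppose that each edge $e\in\EE(U)$ satisfies at least one of the following conditions:
\begin{enumerate}
\item[(a)] $\Var(\nabla\phi_e)\geq\sigma^2$;
\item[(b)] $V_e(m_e+\sigma)+V_e(m_e-\sigma)-2V_e(m_e)\leq1$, where $m_e:=\mu(\nabla\phi_e)$.
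\end{enumerate}
Then $\mu$ is $c\sigma$-rough in $U$.
\end{theorem}

The theorem has a converse. If $\gamma_U(\cdot,\xi)$ is $s$-rough in $U$, then taking for $f$ the restriction of $\delta_y-\delta_x$ to $U$ gives $\Var(\nabla\phi_e)\geq s^2/2D$ for each $e=xy\in\EE(U)$. Thus the order of the bound is optimal in terms of the smallest gradient variance.

\begin{theorem}[delocalisation at any slope]\label{thm:slope}
Let $\mathbb G$ be shift-invariant, and let $V$ be a shift-invariant, finite, convex potential with $V_e(k)\to\infty$ as $|k|\to\infty$. For all $R,s>0$ there is a $\beta_0>0$ such that the following holds for the potential $\beta V$ whenever $0<\beta\leq\beta_0$ and $|u|\leq R$. Every periodic measure of slope $u$ is $s$-rough, and there is no extremal Gibbs measure with a shift-invariant gradient of slope $u$.
\end{theorem}

For planar graphs, \cite[Subsection~3.2]{LO} explains how results of Sheffield replace a Gibbs measure with an ergodic gradient by an extremal one of the same slope. Wherever those results apply, the theorem therefore excludes all Gibbs measures with an ergodic gradient of slope $u$. We make no use of them. For the potentials considered in~\cite{LO}, the next theorem gives a stronger conclusion directly.

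\begin{theorem}[delocalisation for all boundary conditions]\label{thm:uniform}
Let $\sigma\geq\sigma_0$ be an integer and let $V$ be a finite potential. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $|V_e(k+j)-V_e(k)|\leq\varepsilon_0$ for all $e$, all $k$, and all $|j|\leq\sigma$;
\item[(b)] $V$ is convex, and $V_e(k+\sigma)+V_e(k-\sigma)-2V_e(k)\leq1$ for all $e$ and $k$.
\end{enumerate}
Then every local measure $\gamma_U(\cdot,\xi)$ is $c\sigma$-rough in $U$, and there is no Gibbs measure.
\end{theorem}

Condition~(a) holds for $\beta V$ with $\sigma=\lfloor\varepsilon_0/\beta\rfloor$ whenever $V$ is $1$-Lipschitz. The last item below shows that $\beta_0$ must in general depend on $R$ in Theorem~\ref{thm:slope}.

\begin{corollary}\label{cor:examples}
The following statements hold.
\begin{enumerate}
\item If each $V_e$ is even and convex, and $V_e(\sigma)-V_e(0)\leq1/2$ for some $\sigma\geq\sigma_0$, then $\gamma_U(\cdot,0)$ is $c\sigma$-rough in $U$. In particular, a uniformly random $M$-Lipschitz function which vanishes off $U$ is $cM$-rough for $M\geq\sigma_0$.
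\item For $V(k)=\beta|k|^p$ with $p>0$ and $\beta\leq\beta_0(p,D)$, the measure $\gamma_U(\cdot,0)$ is $c(p,D)\beta^{-1/p}$-rough in $U$. If $p\leq2$, this holds for every boundary condition.
\item For the solid-on-solid model on $\Z^2$ at any $\beta>0$, each periodic measure of slope $(u_1,u_2)$ is $c\sigma$-rough, provided that $\sigma:=|u_1|\wedge|u_2|\geq\sigma_0$.
\item Assign one finite convex function $V$, tending to infinity in both directions, to all positively oriented edges of $\Z^2$. Then $\beta V$ has no Gibbs measure for some $\beta>0$ if and only if $V^{(2)}(k):=V(k+1)+V(k-1)-2V(k)$ is bounded.
\end{enumerate}
\end{corollary}

Finally we state the criterion on which these results are based.

\begin{theorem}[flatness criterion]\label{thm:flat}
Let $V$ be any potential, let $\mu$ be Gibbs in $U$, and let $\ell\geq\ell_0$ be an integer. Given real numbers $\lambda_e$, put $W_e(k):=V_e(k)-\lambda_ek$ and
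\[
\omega_e:=\max_{|j|\leq\ell}W_e(\nabla\phi_e+j)-W_e(\nabla\phi_e).
\]
If $\mu\big(\prod_{e\in A}(1\wedge\omega_e)\big)\leq\varepsilon_0^{|A|}$ for every $A\subset\EE(U)$, then $\mu$ is $c\ell$-rough in $U$.
\end{theorem}

\section{Background on log-concavity}\label{sec:background}

This section prepares three lemmas. The first is used throughout, and the other two only for convex potentials.

\subsection{Log-concave laws on the integers}

A probability mass function $p$ on $\Z$ is \emph{log-concave} if $-\log p$ is convex.

\begin{lemma}\label{lem:lc}
Let $p$ be log-concave, let $v,w\geq1$ and $a$ be integers, and let $\theta>0$.
\begin{enumerate}
\item If $p(k+v)p(k-v)\geq p(k)^2/4$, then $p(k)\leq2/v$.
\item The variance of $p$ is at most $C/(\max p)^2$.
\item We have $\sum_{k:\,p(k)\leq\theta}\big(p(k)-p(k-1)\wedge p(k+1)\big)_+\leq2\theta$.
\item We have $\sum_{k\in a+w\Z:\,p(k)\leq\theta}p(k)\leq1/w+2\theta$.
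\end{enumerate}
\end{lemma}

\begin{proof}
If one of $p(k\pm v)$ is at least $p(k)/2$, then $p\geq p(k)/2$ at $v+1$ consecutive points. This proves~(1). It also shows that $p(k\pm v)<p(k)/2$ when $k$ is a mode and $v=\lceil2/p(k)\rceil$. Then $p(k+j)\leq2^{-\lfloor|j|/v\rfloor}p(k)$ for all $j$, and~(2) follows. For~(3), telescope on either side of a mode. For~(4), discard the point of $a+w\Z$ closest to a mode on each side of it. Every other term is at most the average of $p$ over $w$ consecutive points starting at $k$ in the direction of the mode, and these windows are disjoint.
\end{proof}

\subsection{The midpoint inequality}

We use the following result of Klartag and Lehec~\cite{KL}, in the form given in~\cite[Theorem~1.2]{HKS}. If $f_1,f_2,f_3,f_4:\Z^n\to[0,\infty)$ satisfy
\[
f_1(x)f_2(y)\leq f_3\big(\lfloor\tfrac{x+y}2\rfloor\big)f_4\big(\lceil\tfrac{x+y}2\rceil\big)\qquad\text{for all $x,y\in\Z^n$,}
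\]
with coordinatewise rounding, then $(\sum f_1)(\sum f_2)\leq(\sum f_3)(\sum f_4)$.

Given height functions $\phi$ and $\phi'$, let $\psi^-$ and $\psi^+$ be their average rounded down and up. Write $t=\nabla\phi_e$, $t'=\nabla\phi'_e$, and $\bar t=(t+t')/2$. Checking parities shows that $\nabla\psi^-_e$ and $\nabla\psi^+_e$ are $\lfloor\bar t\rfloor$ and $\lceil\bar t\rceil$ in some order. If $V_e$ is convex and finite at $t$ and $t'$, then passing from $(\phi,\phi')$ to $(\psi^-,\psi^+)$ lowers the total energy on $e$ by
\begin{equation}\label{eq:gain}
\Gamma_e:=V_e(t)+V_e(t')-2V_e(\bar t)=\int_0^{|t-t'|/2}\big(V_e'(\bar t+s)-V_e'(\bar t-s)\big)\,ds.
\end{equation}
The integrand is nonnegative and non-decreasing, and it is unchanged if a linear function is added to $V_e$.

\begin{lemma}\label{lem:midpoint}
Let $V$ be convex, let $\mu$ be pure in $U$, and let $A\subset\EE(U)$. Let $F$, $G$, and $K$ be bounded nonnegative functions of finitely many heights. Suppose that
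\[
F(\phi)G(\phi')\leq K(\psi^-)K(\psi^+)\,e^{\sum_{e\in A}\Gamma_e}
\]
whenever $\phi$ and $\phi'$ have finite energy on $A$. Then $\mu(F)\mu(G)\leq\mu(K)^2$.
\end{lemma}

\begin{proof}
For a local measure, apply the cited inequality to $F$, $G$, $K$, and $K$, each multiplied by the weight. An extremal Gibbs measure is a limit of local measures in total variation on every finite set, by backward martingale convergence, so the inequality passes to it.
\end{proof}

\subsection{The law of a single height difference}

\begin{lemma}\label{lem:edge}
Let $V$ be convex, let $\mu$ be pure in $U$, and let $e\in\EE(U)$. Then $t=\nabla\phi_e$ has a log-concave law; write $m$ for its mean and $s$ for its standard deviation. For each $\eta\in(0,1)$ there is a $c_\eta>0$, depending only on $\eta$, with the following property. If $s\geq1/c_\eta$, then there is an interval $J\ni m$ on which $V_e$ is finite and its slope varies by at most $1/(c_\eta s)$, and such that
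\[
\mu\big([t-c_\eta s,t+c_\eta s]\subset J\big)\geq1-\eta.
\]
\end{lemma}

\begin{proof}
Let $p$ be the law of $t$. Lemma~\ref{lem:midpoint}, applied to functions of $t$, shows that the support of $p$ has no gaps and that
\begin{equation}\label{eq:curv}
p(k-1)p(k+1)\leq e^{-V_e^{(2)}(k)}p(k)^2
\end{equation}
in the interior of the support. Thus $p$ is log-concave, and $M:=\max p\leq C/s$.

Fix a small $\theta<\eta/4$, and let $s$ be large in terms of $\theta$. Put $J:=[a,b]$, where $a$ is minimal with $\mu(t\leq a)\geq\theta$ and $b$ is maximal with $\mu(t\geq b)\geq\theta$. Then $a<b$. If $q:=p(a)/p(a+1)<1$, log-concavity gives $\theta\leq M/(1-q)$. Hence $\log(p(a+1)/p(a))\leq2M/\theta$, and the symmetric bound holds at $b$. By~\eqref{eq:curv}, the slope of $V_e$ varies by at most $4M/\theta$ on $J$. The event in the lemma fails with probability at most $2\theta+2(c_\eta s+1)M$, which is at most $\eta$ if $c_\eta$ is small.

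Finally, if $m\notin J$, then $\mu(|t-m|)\leq2\sqrt\theta s$ by the Cauchy--Schwarz inequality, applied on the side of $m$ away from $J$. But $M\leq C/s$ implies $\mu(|t-m|)\geq cs$ for large $s$, with an absolute constant $c$. This is a contradiction when $\theta$ is small.
\end{proof}

\section{Removing the integer constraint}\label{sec:flat}

This section is devoted to Theorem~\ref{thm:flat}. We work on a probability space $\Prob$ carrying $\phi\sim\mu$ and additional randomness. A large initial scale $r_0$ is chosen in terms of $D$, and then $\varepsilon_0$ and $\ell_0$ are chosen in terms of $r_0$. The constants $c$ and $C$ do not depend on $r_0$.

Put $L:=(\ell-2)/2$ and $N:=200$. Let $\kappa$ be the probability density proportional to $(1-y^2)_+^N$. The function $\Psi(y):=(1-y^2)^{-2}\geq1$ has a finite $80$th moment under $\kappa$. For $|y|<1$ and $s\in\R$,
\begin{equation}\label{eq:kappa}
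\begin{gathered}
\kappa(y+s)\kappa(y-s)\geq\kappa(y)^2\big(1-4Ns^2\Psi(y)\big),\\
0\leq-(\log\kappa)''(y)\leq4N\Psi(y).
\end{gathered}
\end{equation}
The first inequality is trivial if $4s^2\Psi(y)\geq1$. Otherwise $|y\pm s|<1$, and it follows from Bernoulli's inequality and $(1-(y+s)^2)(1-(y-s)^2)\geq(1-y^2)^2-4s^2$.

\subsection{From integer to real heights}

Define $b:U\to\R$ by requiring that $\sum_e\lambda_e\nabla h_e=\langle b,h\rangle$ for all $h$ vanishing off $U$. Sample the following variables, independently of each other and of $\phi$:
\begin{itemize}
\item for $x\in U$, a variable $\zeta_x\in[-\frac12,\frac12)$ with density proportional to $e^{-b_x\zeta}$;
\item for $e\in\EE(U)$, a variable $Y_e$ with density $\kappa$.
\end{itemize}
Put $\zeta:=0$ off $U$, and let $X:=\phi+\zeta$. Then $\phi$ is obtained from $X$ by rounding. Given $\phi$ off $U$, the density of $X|_U$ is proportional to $e^{-\langle b,X\rangle}\prod_{e\in\EE(U)}e^{-W_e(\nabla\phi_e)}$.

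For $e\in\EE(U)$, put
\[
a_e:=\nabla X_e-LY_e,\qquad M_e:=\max\{W_e(k):k\in\Z,\ |k-a_e|\leq L+1\}.
\]
Since $|\nabla\phi_e-a_e|\leq L+1$, we have $0\leq M_e-W_e(\nabla\phi_e)\leq\omega_e$. Declare each edge a \emph{defect}, independently, with probability $1-e^{W_e(\nabla\phi_e)-M_e}\leq1\wedge\omega_e$. By hypothesis,
\begin{equation}\label{eq:defects}
\Prob(\text{all edges in $A$ are defects})\leq\varepsilon_0^{|A|}.
\end{equation}

We shall modify $X$ on $U$ in finitely many steps, while keeping track of a \emph{history} and of a collection of blocks determined by the history. A \emph{block} is a finite connected set of vertices, marked either \emph{charged} or \emph{neutral}. Blocks may overlap. An edge in $\EE(U)$ is \emph{free} if it is not contained in a block. A function $h:\VV\to\R$ is \emph{admissible} if it vanishes off $U$, is constant on every block, and is an integer on every charged block. Put
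\[
\Pi(X):=e^{-\langle b,X\rangle}\prod_{e\text{ free}}\kappa\Big(\frac{\nabla X_e-a_e}L\Big).
\]
This function is log-concave. Every step will preserve the following property.
\begin{itemize}
\item[($\star$)] Given the history, $X|_U$ has a density $F\Pi$, where $F(X+h)=F(X)$ for all admissible $h$. Moreover, $(\nabla X_e-a_e)/L=Y_e$ on every free edge.
\end{itemize}

Initially the history consists of $\phi$ off $U$, the numbers $a_e$, and the set of defects. The blocks are the defects, viewed as pairs of vertices, and are all charged. In the conditional density of $X$, the factor $\kappa((\nabla X_e-a_e)/L)$ of an edge is multiplied by the constant $e^{-M_e}$ if $e$ is not a defect, and by $e^{-W_e(\nabla\phi_e)}-e^{-M_e}$ if it is. The latter is invariant under adding the same integer at both endpoints. Thus ($\star$) holds initially.

\subsection{Neutralising a block}

To \emph{place} a block $Q$ means to add it to the collection and to delete the charged blocks contained in it. If $Q\not\subset U$, we may place $Q$ as a neutral block without changing $X$. This preserves ($\star$): a function which is admissible afterwards vanishes on $Q$, so it was admissible before, and the factors of the edges which cease to be free can be moved into $F$.

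Now let $Q\subset U$ be connected, and let $g\neq0$ be admissible, both determined by the history. Assume that $g$ vanishes off $Q$, that $\nabla g$ vanishes on the edges not contained in $Q$, that $g=1$ on the charged blocks contained in $Q$, and that $g=0$ on all other charged blocks. An \emph{attempt} with $(Q,g)$ is the following step. Sample $\tau$ uniformly in $[-\frac12,\frac12]$, independently of everything so far, and replace $X$ by $X':=X+\tau g$. \emph{Accept} the attempt with probability
\[
\alpha:=\frac{\underline\Pi(X')}{\Pi(X)}\leq1,\qquad\text{where}\quad\underline\Pi(X'):=\min_{|v|\leq1/2}\Pi(X'+vg).
\]
Place $Q$ as a neutral block if the attempt is accepted, and as a charged block if it is rejected. Note that $X$ is replaced in both cases.

Let $C_1:=25D^2(1+\int\Psi\kappa)$. The attempt is \emph{calm} if $\sum_e\Psi(Y_e)|\nabla g_e|^2\leq C_1$. We add to the history which of three outcomes occurred: acceptance, calm rejection, or other rejection.

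\begin{lemma}\label{lem:attempt}
An attempt preserves \textup{($\star$)}. Given the history before the attempt, a calm rejection has probability at most $C/L$.
\end{lemma}

\begin{proof}
The gradient of $g$ is supported on free edges contained in $Q$. These cease to be free, so the second part of ($\star$) is preserved. It also follows that the indicator $\chi(X)$ of calmness is a function of the gradients of $X$ in $Q$. The unnormalised density of $X'$ on acceptance is
\[
\underline\Pi(X')\int_{-1/2}^{1/2}F(X'-\tau g)\,d\tau,
\]
and on calm rejection it is
\[
\int_{-1/2}^{1/2}F(X'-\tau g)\big(\Pi(X'-\tau g)-\underline\Pi(X')\big)\chi(X'-\tau g)\,d\tau.
\]
For the third outcome, replace $\chi$ by $1-\chi$. Let $\Pi'$ be defined like $\Pi$, but for the new collection of blocks. Then $\Pi(X'+vg)$ equals $\Pi'(X')$ times a function of $v$ and of the gradients of $X'$ in $Q$. This function is unchanged by adding to $X'$ any $h$ which is constant on $Q$.

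After a rejection, every admissible function was also admissible before, so ($\star$) holds. After an acceptance, let $h$ be admissible, with the value $t\in\R$ on $Q$. Then $h-tg$ was admissible before, so
\[
F(X'+h-\tau g)=F(X'+(t-\tau)g).
\]
The right side is $1$-periodic in $\tau$, because $g$ was admissible. Its integral is therefore independent of $t$, and ($\star$) holds again.

For the second claim, condition also on the class of $X$ modulo $\Z g$, and write $X=X_0+kg$. Since $F$ is constant on this class, $k$ has the log-concave law $p(k)\propto\Pi(X_0+kg)$. Log-concavity of $\Pi$ gives
\[
\alpha\geq\frac{p(k-1)\wedge p(k+1)}{p(k)}.
\]
Put $v:=\lfloor L/\sqrt{8NC_1}\rfloor$. If the attempt is calm, then~\eqref{eq:kappa} yields
\[
\frac{p(k+v)p(k-v)}{p(k)^2}\geq1-\frac{4Nv^2}{L^2}\sum_e\Psi(Y_e)|\nabla g_e|^2\geq\frac12,
\]
so that $p(k)\leq2/v$ by Lemma~\ref{lem:lc}(1). By Lemma~\ref{lem:lc}(3), a calm rejection has probability at most $4/v$.
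\end{proof}

\subsection{The multiscale procedure}

Let $r_{j+1}:=r_j^{3/2}$, and let $n_j$ be the largest integer with $5^{n_j+1}\leq r_j^{1/4}$. Then $n_j\geq\frac1{10}\log r_j$ for large $r_0$. The procedure runs in stages $j=0,1,\dots$. At the start of stage $j$ we have a set $Z_j$ of vertices, called \emph{seeds}, such that every charged block is contained in $B(z,r_j)$ for some $z\in Z_j$. The set $Z_0$ consists of the endpoints of the defects.

A neutral block placed during stage $j$ is said to have \emph{level} $j$. The construction will ensure that blocks of level $j$ have diameter at most $2r_j^{5/4}$, and are at distance at least $r_{j+1}/2$ from each other. Let $d_j$ be the path pseudometric in which an edge has length zero if it is contained in a neutral block of level less than $j$, and length one otherwise.

\begin{lemma}\label{lem:metric}
We have $d\leq2d_j+r_j$.
\end{lemma}

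\begin{proof}
We show by induction that $d\leq A_jd_j+r_j$, where $A_j:=\prod_{i<j}(1+9r_i^{-1/4})\leq2$. The case $j=0$ is clear. Take a $d_{j+1}$-geodesic from $x$ to $y$. When it meets a block of level $j$, delete its portion up to the last visit to that block, and continue from there. If there are $n$ deletions, there remain $n+1$ pieces of total $d_j$-length at most $d_{j+1}(x,y)$. The case $n=0$ is immediate. For $n\geq1$, the induction hypothesis gives
\begin{align*}
d(x,y)&\leq A_jd_{j+1}(x,y)+(n+1)r_j+2nr_j^{5/4}\\
&\leq A_jd_{j+1}(x,y)+3(n-1)r_j^{5/4}+r_{j+1}.
\end{align*}
The $n-1$ middle pieces join distinct blocks of level $j$, and hence $(n-1)(r_{j+1}/2-r_j)\leq A_jd_{j+1}(x,y)$. Since $r_{j+1}/2-r_j\geq r_{j+1}/3$, the induction step follows.
\end{proof}

We now describe stage $j$. A seed $z\in Z_j$ is \emph{isolated} if no $z'\in Z_j$ satisfies $4r_j<d(z,z')\leq r_{j+1}$. Choose by a fixed rule a maximal set of isolated seeds at mutual distances greater than $4r_j$, and call its elements \emph{centres}. Their mutual distances then exceed $r_{j+1}$. Each charged block is either contained in $B(z,5r_j)$, or at distance more than $r_{j+1}-r_j$ from a given centre $z$.

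Treat the centres one at a time. For a centre $z$, run through the radii $\rho=5^ir_j$ with $i=1,\dots,n_j$ in increasing order, and put $Q:=B(z,5\rho)\subset B(z,r_j^{5/4})$.
\begin{itemize}
\item If $Q\not\subset U$, place $Q$ as a neutral block.
\item If $Q\subset U$, make an attempt with $Q$ and $g:=\big(1-d_j(\cdot,B(z,\rho))/\rho\big)_+$.
\end{itemize}
As soon as a neutral block is placed, delete the seeds in $B(z,4r_j)$ and move to the next centre. The seeds which remain at the end of the stage form $Z_{j+1}$.

Let us check that the attempts are legitimate. The function $g$ equals one on $B(z,\rho)$ and is constant on the neutral blocks of level less than $j$. By Lemma~\ref{lem:metric} it vanishes off $B(z,4\rho)$, and in particular on the blocks placed around other centres in this stage. Every charged block is either contained in $B(z,\rho)$ or disjoint from $Q$. Thus $(Q,g)$ has the required properties. Moreover $|\nabla g|\leq1/\rho$, and $Q$ contains at most $25D^2\rho^2$ edges, so that
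\begin{equation}\label{eq:energy}
\|\nabla g\|_2^2\leq25D^2.
\end{equation}
The claims about the size and separation of neutral blocks are clear. A charged block within distance $r_j$ of a deleted seed and contained in the corresponding ball has itself been deleted. If all attempts at $z$ are rejected, then $z$ remains a seed, and the resulting charged block lies in $B(z,r_{j+1})$. Hence $Z_{j+1}$ has the property required at the start of stage $j+1$.

Once $r_j$ exceeds the diameter of the union of $U$ and its neighbours, every seed is isolated and the first ball $Q$ is not contained in $U$. The procedure thus ends after a bounded number of steps, with no charged blocks left.

\subsection{Seeds are rare}

\begin{lemma}\label{lem:seeds}
For every vertex $z$ and every $j$, we have $\Prob(z\in Z_j)\leq r_j^{-14}$.
\end{lemma}

\begin{proof}
We introduce three types of events, each with a \emph{territory} and a \emph{cost}.
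\begin{itemize}
\item $\mathcal E(z)$ is the event that $z\in Z_0$. Its territory is $B(z,1)$ and its cost is $D\varepsilon_0$.
\item $\mathcal R_j(z)$ is the event that, for one of the radii $\rho$ of stage $j$, the sum of $\Psi(Y_e)$ over the edges of $\EE(U)$ contained in $B(z,5\rho)$ exceeds $C_1\rho^2$.
\item $\mathcal C_j(z)$ is the event that $z$ is a centre in stage $j$, and that $n_j$ calm rejections occur at $z$.
\end{itemize}
The last two events have territory $B(z,r_j^{5/4})$ and cost $r_j^{-72}$.

For events of a single type with disjoint territories, the probability that all occur is at most the product of their costs. For the first type this follows from~\eqref{eq:defects} and a union bound. Events of the second type with disjoint territories are independent. The Marcinkiewicz--Zygmund inequality for the $80$th moment bounds the probability for one radius by $C\rho^{-80}$, so $\Prob(\mathcal R_j(z))\leq Cr_j^{-80}\leq r_j^{-72}$. For the third type, apply Lemma~\ref{lem:attempt} to the relevant attempts in the order in which they occur. This gives a factor $(C/L)^{n_j}$ for each event, which is at most $r_j^{-72}$ when $L$ is large. For a family of mixed types with disjoint territories, we take the geometric mean of the three bounds. The probability that all its events occur is thus at most the product of the cube roots of the costs, which we call the \emph{weight} of the family.

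Define \emph{witnesses} recursively. The only witness for $(z,0)$ is $\{\mathcal E(z)\}$. A witness for $(z,j+1)$ is one of the following:
\begin{itemize}
\item the union of a witness for $(z,j)$ and one for $(z',j)$, where $4r_j<d(z,z')\leq r_{j+1}$;
\item a singleton $\{\mathcal R_j(z')\}$ or $\{\mathcal C_j(z')\}$, where $d(z,z')\leq4r_j$.
\end{itemize}
By induction, the territories in a witness for $(z,j)$ are disjoint and lie in $B(z,2r_j)$.

If $z\in Z_j$, then all events of some witness for $(z,j)$ occur. Indeed, a seed which survives stage $j$ is either not isolated, or lies within distance $4r_j$ of a centre $z'$ at which all $n_j$ attempts were rejected. Unless $\mathcal R_j(z')$ occurs, all these attempts were calm, because $|\nabla g|\leq1/\rho$.

Let $\pi_j$ be the supremum over $z$ of the total weight of the witnesses for $(z,j)$. Then $\Prob(z\in Z_j)\leq\pi_j$, and
\[
\pi_0=(D\varepsilon_0)^{1/3},\qquad\pi_{j+1}\leq Dr_j^3\pi_j^2+32Dr_j^{-22}.
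\]
Choose $\varepsilon_0$ so that $\pi_0\leq r_0^{-14}$. If $\pi_j\leq r_j^{-14}$, then $\pi_{j+1}\leq33Dr_j^{-22}\leq r_j^{-21}=r_{j+1}^{-14}$.
\end{proof}

\subsection{The Mermin--Wagner argument}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Fix $m$ and $f$, and assume that $\|f\|_U=1$. Let $h:=\Delta_U^{-1}f$, extended by zero. Then $\|\nabla h\|_2=1$, and $\langle f,g\rangle=\langle\nabla h,\nabla g\rangle$ for all $g$ vanishing off $U$. From now on $X$, $\Pi$, and the blocks refer to the end of the procedure.

\emph{Step 1: an admissible approximation of $h$.}
Partition $\VV$ into classes by merging any two vertices which lie in a common block. In each class choose a representative, outside $U$ if possible. Let $g(x)$ be the value of $h$ at the representative of the class of $x$. Every real multiple of $g$ is admissible, since no block is charged.

We have $g(x)=h(x)$ if $x$ lies in no block. Otherwise, let $j$ be the highest level of a block in the class of $x$. This class has diameter at most $r_{j+1}$ by Lemma~\ref{lem:metric}, and it contains a point of $Z_j$. For given $x$ and $j$, this situation therefore has probability at most $Dr_{j+1}^2r_j^{-14}=Dr_j^{-11}$. Summing along a geodesic shows that in this situation
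\[
|g(x)-h(x)|^2\leq r_{j+1}\sum_{e\subset B(x,r_{j+1})}|\nabla h_e|^2.
\]
Each edge lies in at most $Dr_{j+1}^2$ of these balls. Since $\Psi(Y_e)$ has a bounded second moment, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:approx}
\Ex\sum_{e\in\EE(U)}\Psi(Y_e)|\nabla(g-h)_e|^2\leq C\sum_jr_j^{-11/2}r_{j+1}^3\leq\frac C{r_0}.
\end{equation}
For large $r_0$, it follows that
\begin{equation}\label{eq:g}
\Ex|\langle f,g\rangle-1|\leq\frac18
\qquad\text{and}\qquad
\Ex\sum_{e\in\EE(U)}\Psi(Y_e)|\nabla g_e|^2\leq C.
\end{equation}

\emph{Step 2: fluctuations of $X$.}
Condition on the history and, if $g\neq0$, on the line $X+\R g$. By~($\star$), the density on this line is proportional to $t\mapsto\Pi(X+tg)$. This function is twice continuously differentiable. It has compact support, because $\nabla g$ is nonzero on some free edge. Put $S:=-\partial_t\log\Pi(X+tg)|_{t=0}$. Integration by parts, \eqref{eq:kappa}, and~\eqref{eq:g} give
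\[
\Ex S^2=\Ex\big[-\partial_t^2\log\Pi(X+tg)|_{t=0}\big]\leq C/L^2.
\]
Let $T:=\langle f,X\rangle-m-\Ex\langle f,\zeta\rangle$, and for $a>0$ let $\Phi(T)$ be $T$ truncated to $[-2a,2a]$. Integrating by parts again,
\[
\Ex\big[1(|T|<2a)\langle f,g\rangle\big]=\Ex[\Phi(T)S]\leq Ca/L.
\]
Together with~\eqref{eq:g}, this yields $\Prob(|T|<2a)\leq1/8+Ca/L$.

\emph{Step 3: the added noise is small.}
We have $X=\phi+\zeta+\sum_n\tau_ng_n$, where $n$ runs over the attempts. Thus
\[
T-(\langle f,\phi\rangle-m)=\langle f,\zeta-\Ex\zeta\rangle+\sum\nolimits_n\tau_n\langle\nabla h,\nabla g_n\rangle.
\]
The terms on the right are orthogonal, because each $\tau_n$ is centred and independent of all that precedes it. The first has second moment at most $\|f\|_2^2\leq2D$. An edge on which $\nabla g_n\neq0$ is never free after attempt $n$, so the gradients $\nabla g_n$ have disjoint supports. By~\eqref{eq:energy}, we get $\sum_n\langle\nabla h,\nabla g_n\rangle^2\leq25D^2$. The right side thus has second moment at most $C$, and
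\[
\Prob\big(|\langle f,\phi\rangle-m|<a\big)\leq\frac18+\frac{Ca}L+\frac C{a^2}.
\]
This is at most $1/2$ for $a=c\ell$, when $c$ is small and $\ell_0$ is large.
\end{proof}

\section{Convex potentials and the rarity of stiff edges}\label{sec:convex}

The hypothesis of Theorem~\ref{thm:flat} concerns all sets of edges. We show in this section that for convex potentials it follows from an estimate on single edges, and then deduce Theorem~\ref{thm:main}. Put $\eta:=1/4D$. Given an integer $w$ and real numbers $\lambda_e$, call an edge $e$ \emph{slack} for $\phi$ if $W_e(k)=V_e(k)-\lambda_ek$ is finite and $1/w$-Lipschitz on $[\nabla\phi_e-w,\nabla\phi_e+w]$.

\begin{lemma}\label{lem:slack}
Let $V$ be convex, let $\mu$ be pure in $U$, and let $w$ be large in terms of $D$. If every edge in $\EE(U)$ is slack with probability at least $1-\eta$, then $\mu$ is $cw$-rough in $U$.
\end{lemma}

\begin{proof}
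We choose a small $\delta>0$ in terms of $D$, and then take $w$ large in terms of $\delta$. Until the last line, $C$ does not depend on $\delta$. Put
\[
\ell:=\lfloor\delta^3w\rfloor,\qquad\Theta:=\delta^{-1/5},\qquad v:=\lfloor w/8\Theta\rfloor.
\]
Let $I_e$ be the union of the intervals $[k,k+1]$ on which $W_e$ is finite and has slope at most $\delta^{-2}/w$ in absolute value. By convexity, $I_e$ is an interval. Call $e$ \emph{stiff} if $[\nabla\phi_e-\ell,\nabla\phi_e+\ell]\not\subset I_e$. If $e$ is not stiff, then $\omega_e\leq\delta$. We claim that for every nonempty $A\subset\EE(U)$,
\begin{equation}\label{eq:stiff}
\mu(\text{all edges in $A$ are stiff})\leq(C\delta^{3/5})^{|A|/2D^2}.
\end{equation}
Since $1\wedge\omega_e\leq\delta+1(\text{$e$ is stiff})$, this implies the hypothesis of Theorem~\ref{thm:flat} for small $\delta$. We prove~\eqref{eq:stiff} by averaging a stiff configuration with a typical one.

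\emph{Step 1: the typical configurations.}
Choose an endpoint in $U$ for each edge of $A$. We can select at least $|A|/D^2$ of the edges so that their chosen endpoints are distinct and pairwise non-adjacent. Call this set of endpoints $P_0$, and write $e(x)$ for the selected edge at $x\in P_0$. For each $x$, all edges at $x$ are slack with probability at least $3/4$. By Markov's inequality, with probability at least $1/2$ this happens at half or more of the vertices of $P_0$. Hence there is a set $P\subset P_0$ of size $n\geq|P_0|/2$ such that all edges at all vertices of $P$ are slack with probability at least $2^{-|P_0|-1}\geq8^{-n}$.

Cover $\R/2w\Z$ with at most $3/\delta$ intervals of length $\delta w$. By the pigeonhole principle there are numbers $z_x$ such that the event
\[
\mathcal T:=\bigcap_{x\in P}\big\{\text{all edges at $x$ are slack, and }\nabla\phi_{e(x)}\in z_x+[0,\delta w]+2w\Z\big\}
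\]
has probability at least $(\delta/24)^n$.

\emph{Step 2: the midpoints.}
Suppose that $e(x)$ is stiff for $\phi$ for all $x\in P$, that $\phi'\in\mathcal T$, and that both have finite energy on the edges at $P$. Let $\psi^\pm$ and $\Gamma_e$ be as in~\eqref{eq:gain}, and put $\Gamma_x:=\sum_{e\ni x}\Gamma_e$. Fix $x\in P$ with $\Gamma_x\leq\Theta$. We derive two properties of $\psi^\pm$ at $x$.

First consider $e=e(x)$, with the notation $t$, $t'$, $\bar t$ of~\eqref{eq:gain}. Note that $[t'-w,t'+w]\subset I_e$. If $t$ were more than $\delta w$ to the right of $I_e$, then the slope of $W_e$ would exceed $\delta^{-2}/w$ on $(t-\delta w,t)$, while it is at most $1/w$ on $(t',t'+\delta w)$. This would give $\Gamma_e\geq\delta^{-1}-\delta>\Theta$. The same applies on the left. As $e$ is stiff for $\phi$, we conclude that $t$ is within $\delta w$ of a finite endpoint $q$ of $I_e$. Hence
\[
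\bar t\in\tfrac12(q+z_x)+[-\delta w/2,\delta w]+w\Z.
\]
There are at most two choices for $q$. Therefore both $\nabla\psi^\pm_{e(x)}$ belong to a deterministic set $S_x\subset\Z$ which is a union of at most $4\delta w$ residue classes modulo $w$.

Next consider any edge $e\ni x$. On $(\bar t-w/4,\bar t+w/4)$, the function $V_e$ is finite and its slope varies by at most $(4\Gamma_e+2)/w$. If $|t-t'|\geq w$, this follows from the monotonicity of the integrand in~\eqref{eq:gain}. If $|t-t'|<w$, it holds because $e$ is slack for $\phi'$. Call $x$ \emph{loose} for a height function $\psi$ if
\[
\sum_{e\ni x}\big(V_e(\nabla\psi_e+v)+V_e(\nabla\psi_e-v)-2V_e(\nabla\psi_e)\big)\leq1,
\]
with all terms finite. For $\psi=\psi^\pm$ this sum is at most $v(4\Theta+2D)/w\leq1$. Thus $x$ is loose for both $\psi^-$ and $\psi^+$.

\emph{Step 3: conclusion.}
For $x\in P$, define
\[
K_x(\psi):=1\big(\text{$x$ is loose for $\psi$, and }\nabla\psi_{e(x)}\in S_x\big)+e^{-\Theta/2}.
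\]
For $\phi$ and $\phi'$ as in Step~2, we have $K_x(\psi^-)K_x(\psi^+)e^{\Gamma_x}\geq1$, whether or not $\Gamma_x\leq\Theta$. No edge meets two vertices of $P$. Lemma~\ref{lem:midpoint} therefore gives
\[
\mu(\text{all edges in $A$ are stiff})\,\mu(\mathcal T)\leq\mu\Big(\prod\nolimits_{x\in P}K_x\Big)^2.
\]
Given the heights off $P$, the heights on $P$ are independent and have log-concave laws. By Lemma~\ref{lem:lc}(1), a value of $\phi_x$ which makes $x$ loose has conditional probability at most $2/v$. By Lemma~\ref{lem:lc}(4), the conditional expectation of $K_x$ is then at most
\[
4\delta w\Big(\frac1w+\frac4v\Big)+e^{-\Theta/2}\leq C\delta^{4/5}.
\]
The probability in~\eqref{eq:stiff} is thus at most $(C\delta^{4/5})^{2n}(24/\delta)^n$. Since $n\geq|A|/2D^2$, this proves~\eqref{eq:stiff}. Theorem~\ref{thm:flat} now shows that $\mu$ is $c\ell$-rough, and $\ell\geq cw$.
\end{proof}

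\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $w:=\lfloor c\sigma\rfloor$ for a small $c$. We verify the hypothesis of Lemma~\ref{lem:slack}. Fix $e\in\EE(U)$, and let $s$ be the standard deviation of $\nabla\phi_e$.

If $s\geq\sqrt\eta\,\sigma/4$, take for $\lambda_e$ any slope of $V_e$ on the interval $J$ of Lemma~\ref{lem:edge}. Then $e$ is slack with probability at least $1-\eta$.

If $s<\sqrt\eta\,\sigma/4$, then~(a) fails, so~(b) holds. By the integral formula in~\eqref{eq:gain}, the slope of $V_e$ varies by at most $2/\sigma$ on $(m_e-\sigma/2,m_e+\sigma/2)$. Take for $\lambda_e$ any of these slopes. The edge is then slack whenever $|\nabla\phi_e-m_e|\leq\sigma/4$, and this has probability at least $1-\eta$ by Chebyshev's inequality.
\end{proof}

\section{Delocalisation at any slope}\label{sec:slope}

\subsection{Shift-invariant graphs}

If $\mathcal L$ acts transitively on the vertices, then the slope determines the mean gradients, and Theorem~\ref{thm:slope} follows from condition~(b) of Theorem~\ref{thm:main}. In general we must control the mean gradients inside a fundamental domain. We do this by induction over its vertices.

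\begin{proof}[Proof of Theorem~\ref{thm:slope}]
Take any sequence $\beta\to0$, and for each $\beta$ a measure $\mu$ for $\beta V$ with slope $|u|\leq R$, which is either periodic, or extremal Gibbs with a shift-invariant gradient. Write $\partial V_e(k):=V_e(k+1)-V_e(k)$. For a directed edge $xy$ and an integer $w\geq1$, put
\[
\pi_{xy}(w):=\mu\big(\beta\,\partial V_{xy}(\phi_y-\phi_x+w)>1/w\big).
\]
Call $xy$ \emph{good} if $\pi_{xy}(w)\to0$ along the sequence for every $w$. It suffices to show that, along a subsequence, all directed edges are good. Indeed, an edge fails to be slack with $\lambda_e=0$ with probability at most $\pi_{xy}(w)+\pi_{yx}(w)$, and there are finitely many orbits of edges. So Lemma~\ref{lem:slack} eventually applies, with $w$ as large as we wish. It gives $s$-roughness in the periodic case. In the extremal case it gives $s$-roughness in every $U$, which is impossible.

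The function $\chi(x):=\mu(\phi_x-\phi_o)-u(x)$ is $\mathcal L$-invariant. Pass to a subsequence along which it orders the orbits of vertices in a fixed way. Let $R'$ be an integer such that $|u(y-x)|\leq R'$ on all edges whenever $|u|\leq R$.

\emph{Claim 1: if $\chi(y)\leq\chi(x)$, then $xy$ is good.}
The variable $t=\phi_y-\phi_x$ has mean at most $R'$. Fix $w$ and $\eta'\in(0,1)$. If the standard deviation of $t$ is at least $2w/c_{\eta'}$, then Lemma~\ref{lem:edge} shows that with probability at least $1-\eta'$,
\[
\beta\,\partial V_{xy}(t+w)\leq\beta\,\partial V_{xy}(R')+\frac1{2w}.
\]
Otherwise, Chebyshev's inequality bounds $t$ from above, with the same probability, by a constant which does not depend on $\beta$. In either case $\pi_{xy}(w)\leq\eta'$ for small $\beta$.

\emph{Claim 2: if all edges directed out of $x$ are good, then so are all edges directed into $x$.}
In the periodic case we may assume, by translating, that $x$ is not the root of the torus. Fix a neighbour $y$ of $x$ and integers $w\geq1$ and $v\geq2Dw$. Condition on all heights other than $\phi_x$, and let $q$ be the conditional law of $\phi_x$. Suppose that an integer $k_0$ satisfies
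\begin{equation}\label{eq:balance}
\beta\,\partial V_{xz}(\phi_z-k_0+v)\leq1/v\ \text{ for all $z\sim x$},
\qquad
\beta\,\partial V_{yx}(k_0-\phi_y+w)>1/w.
\end{equation}
By convexity and the first condition, $q(k-1)\geq e^{-D/v}q(k)$ for $k\geq k_0-v$. Hence $q(k)\leq e^D/v$ for $k\geq k_0$. For $k\geq k_0+w$, the two conditions together give
\[
q(k+1)\leq e^{-1/w+D/v}q(k)\leq e^{-1/2w}q(k).
\]
It follows that $q([k_0,\infty))\leq4e^Dw/v$. This bounds the conditional probability that $\phi_x$ itself satisfies~\eqref{eq:balance}, and so
\[
\pi_{yx}(w)\leq\sum_{z\sim x}\pi_{xz}(v)+4e^Dw/v.
\]
Let $\beta\to0$ and then $v\to\infty$ to obtain the claim.

Now go through the orbits of vertices in order of decreasing $\chi$. An edge $xy$ directed out of the current vertex $x$ is good by Claim~1 if $\chi(y)\leq\chi(x)$. If $\chi(y)>\chi(x)$, then $y$ has already been treated, and $xy$ is good by Claim~2 applied at $y$. Thus all directed edges are good.
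\end{proof}

\subsection{Arbitrary boundary conditions and examples}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
In case~(a), apply Theorem~\ref{thm:flat} with $\ell=\sigma$ and $\lambda_e=0$. In case~(b), the assumed inequality extends from integer to real $k$ by linear interpolation. Condition~(b) of Theorem~\ref{thm:main} therefore holds whatever the mean gradients are. Averaging over the boundary condition shows that a Gibbs measure would be $c\sigma$-rough in every $U$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In~(1), all mean gradients vanish by symmetry, so condition~(b) of Theorem~\ref{thm:main} holds. The $M$-Lipschitz model has $V=0$ on $[-M,M]$ and $V=\infty$ elsewhere, and we take $\sigma=M$.

For~(2) with $p\geq1$, take $\sigma=\lfloor(2\beta)^{-1/p}\rfloor$ and use~(1). For $1\leq p\leq2$ we have $|k+\sigma|^p+|k-\sigma|^p-2|k|^p\leq2\sigma^p$, so Theorem~\ref{thm:uniform}(b) applies. For $p<1$, Theorem~\ref{thm:uniform}(a) applies with $\sigma=\lfloor(\varepsilon_0/\beta)^{1/p}\rfloor$.

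In~(3), an edge in direction $i$ has mean gradient $u_i$. The function $\beta|\cdot|$ is affine on $[u_i-\sigma,u_i+\sigma]$, so condition~(b) of Theorem~\ref{thm:main} holds for every $\beta$.

For~(4), if $V^{(2)}$ is bounded, then Theorem~\ref{thm:uniform}(b) applies for small $\beta$. For the converse we use the standard contour argument. Given $\beta$, choose $k$ such that $K:=\beta V^{(2)}(k)/2$ is large. Consider the local measure in a box with boundary condition $k(x_1+x_2)$, and put $\psi_x:=\phi_x-k(x_1+x_2)$. Adding a linear function to $V$ does not change this measure. Hence $\psi$ has zero boundary values and a convex potential $W$ with $W(0)=0$ and $W(\pm1)=K$.

Suppose that $\psi_x\geq n+1$ for some $n\geq0$. Let $S$ be the component of $x$ in $\{\psi\geq1\}$, with its holes filled. Lowering $\psi$ by one on $S$ reduces the energy by at least $K$ for each boundary edge of $S$. Summing over $S$ gives $\mu(\psi_x\geq n+1)\leq\frac12\mu(\psi_x\geq n)$ when $K$ is large, and the same holds for $-\psi$. The local measures are therefore tight, and any subsequential limit as the box grows is a Gibbs measure.
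\end{proof}

\end{document}
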